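\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\ave}[1]{\left\langle#1\right\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\bn}{\mathbf n}

\begin{document}

\title[Pair correlation for ellipses and ellipsoids]{The pair correlation function of the eigenvalues of ellipses and ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be a non-circular ellipse, with Dirichlet or Neumann boundary conditions, or the surface of an ellipsoid with three distinct axes. We show that the Laplace eigenvalues in each symmetry class of $\Omega$ have Poissonian pair correlation, as predicted by Berry and Tabor. No genericity or Diophantine hypothesis on the axes is needed. For the full spectrum there is in addition an atom at the origin, whose mass we determine. The problem is reduced to counting lattice points in a thin neighbourhood of a non-quadratic cone in $\R^4$, with enough uniformity in the lattice to reach the separatrix and the whispering gallery.
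\end{abstract}
\maketitle

\section{Introduction}

A sequence $\lambda_1\le\lambda_2\le\cdots$ has density $\rho>0$ if
\[
\#\{j:\lambda_j\le E\}\sim\rho E,\qquad E\to\infty .
\]
By Weyl's law, the Laplace spectrum of a compact surface is such a sequence. Its \emph{pair correlation} is the measure $R_2$ determined by
\[
\lim_{N\to\infty}\frac1N\sum_{1\le i\ne j\le N}\varphi\big(\rho(\lambda_i-\lambda_j)\big)=\int_\R\varphi\,dR_2,\qquad \varphi\in C_c(\R),
\]
when these limits exist. It is \emph{Poissonian} if $R_2$ is Lebesgue measure. Berry and Tabor \cite{BT} conjectured that, once symmetries are removed, the spectrum of a typical integrable system has the local statistics of a Poisson process.

Proofs of Poissonian pair correlation have so far relied on the eigenvalues being the values of a quadratic polynomial. Sarnak \cite{Sa} treated almost all flat two-tori, and Eskin, Margulis and Mozes \cite{EMM05} treated the Diophantine ones. Inhomogeneous forms were handled in \cite{Ma,MM}. Recent additions are three-dimensional boxes \cite{KMW} and the three-particle Sutherland model \cite{Lu}, again under Diophantine conditions. There are also Poisson limit theorems for lattice points near random curves of low regularity \cite{Si,Maj}. For the billiard in an ellipse and for Jacobi's geodesic flow on an ellipsoid, the quantization rules are well understood \cite{WWD,CV}, but as far as we know the spectral statistics have only been studied numerically and heuristically, see e.g.\ \cite{MS}.

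Throughout, $\Omega$ is either a non-circular elliptical domain, with Dirichlet or with Neumann boundary conditions, or the surface of an ellipsoid in $\R^3$ with three distinct axes. The parities under the coordinate reflections split the Laplace spectrum into \emph{symmetry classes}, four for the ellipse and eight for the ellipsoid. Eigenvalues are listed with multiplicity.

\begin{thm}\label{thm:main}
For every such $\Omega$, the eigenvalues in each symmetry class have Poissonian pair correlation. The full spectrum has pair correlation
\[
dR_2=dx+p_\Omega\,\delta_0 ,
\]
where $p_\Omega=1$ for an ellipsoid, and $p_\Omega\in(0,1)$ is given by \eqref{eq:p} for an ellipse.
\end{thm}

For an ellipse, $p_\Omega$ is the proportion of phase space filled by trajectories with elliptic caustics. The atom comes from tunnelling doublets, whose two members lie in different classes. We obtain no rate of convergence, and we do not address higher correlations or the gap distribution.

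We deduce Theorem~\ref{thm:main} from a count of the solutions of a Diophantine inequality. Let $f$ be bounded and holomorphic on the ball $|z|<10r$ in $\C^2$, and real at real points. Write $D_\varrho$ for the closed real disc $|z|\le\varrho$. Assume that
\begin{equation}\label{A}\tag{A}
\det\nabla^2f\ne0\quad\text{on }D_{5r},
\end{equation}
and that one of the following two alternatives holds:
\begin{equation}\label{B}\tag{B}
\parbox{0.85\textwidth}{either the graph of $f$ over $D_{5r}$ contains no line segment;\\[2pt]
or $f(s,s)\equiv0$, every segment in that graph lies over $z_1=z_2$, and $1,s,\phi(s),s\phi(s)$ are linearly independent, where $\phi(s)=\partial_2f(s,s)$.}
\end{equation}
For $v=(v_0,v_1,v_2,v_3)\in\R^4$ put $v'=(v_1,v_2)$ and $z(v)=v'/v_0$. Let $P_0=\{0\}$ in the first case of \eqref{B}, and $P_0=\{v_1=v_2,\ v_3=0\}$ in the second. We call a unimodular lattice $\Lambda\subset\R^4$ \emph{$\Delta$-bounded} if all its sublattices, of any rank, have covolume at least $1/\Delta$, and $P_0\cap\Lambda$ is a lattice in $P_0$ of covolume at most $\Delta$. Let $\mathcal S(T,Z)$ be the set of $v\in\Lambda\setminus P_0$ with
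\[
0<v_0\le ZT,\qquad z(v)\in D_r,\qquad |v_3/v_0-f(z(v))|\le T^{-2}.
\]

\begin{thm}\label{thm:count}
Assume \eqref{A} and \eqref{B}, and let $\Lambda$ be $\Delta$-bounded.

{\rm(i)} For $T\ge T_0$ and $1\le Z\le\Delta^{1/2}$,
\[
\#\mathcal S(T,Z)\ll T^2Z^2\Delta^{5/3}.
\]
Here $T_0$ and the implied constant depend only on $f$ and $r$. The same constants serve for all functions sufficiently close to $f$ on the complex ball (and vanishing on $z_1=z_2$, in the second case of \eqref{B}).

{\rm(ii)} Suppose also that the graph of $f$ does not lie in a quadric. For $\Psi\in C_c((0,\infty)\times\operatorname{int}D_r\times\R)$ put
\[
\Psi_T(v)=\Psi\big(v_0/T,\ z(v),\ T(v_3-v_0f(z(v)))\big).
\]
Then for each coset $\mathcal L$ of $4\Lambda$ in $\Lambda$, as $T\to\infty$,
\[
\sum_{v\in\mathcal L\setminus P_0}\Psi_T(v)=4^{-4}\int_{\R^4}\Psi_T(v)\,dv+o(T^2).
\]
\end{thm}

Part (ii) concerns rational points of height $T$ within $O(T^{-2})$ of a surface. Huang's asymptotic formula \cite{Hu} holds down to distance $T^{-2+\eps}$, and at distance $T^{-2}$ it fails for some rational quadrics. We attach a lattice to each tangent plane, as in \cite{El,Be}, and approximate the resulting family locally by unipotent orbits, as in \cite{Sh}. We use the height functions and the equidistribution theorem of \cite{EMM98}. As in \cite{EMM05}, the main obstacle comes from rational planes close to the cone. Here they are controlled by the geometric condition \eqref{B} instead of a Diophantine one.

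We prove Theorem~\ref{thm:count} in \S\ref{sec:count} and \S\ref{sec:equi}. In \S\ref{sec:spec} we check \eqref{A} and \eqref{B} for the cones attached to $\Omega$. Part (ii) then gives the main term in Theorem~\ref{thm:main}. Part (i), applied after rescaling, disposes of the eigenvalues near the separatrix and the whispering gallery, where both the cone and the quantization rules degenerate.

\section{The counting function}\label{sec:count}

In this section $T$ is large, $1\le Z\le\Delta^{1/2}$, and all constants are uniform in the sense of Theorem~\ref{thm:count}(i).

\subsection{A family of lattices}
Let $X(z)=(1,z,f(z))$, and let $u_f(z)$ be the inverse of the matrix with columns $X,\partial_1X,\partial_2X,e_3$. Thus
\[
u_f(z)v=\big(v_0,\ v'-v_0z,\ v_3-v_0f(z)-\nabla f(z)\cdot(v'-v_0z)\big).
\]
Put
\[
d_T=\operatorname{diag}(T^{-1},1,1,T),\qquad g_T(z)=d_Tu_f(z),\qquad\Lambda_T(z)=g_T(z)\Lambda,
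\]
and $f_{z,T}(\zeta)=T^2\big(f(z+\zeta/T)-f(z)-\nabla f(z)\cdot\zeta/T\big)$. We have $g_T(z)X(z+\zeta/T)=T^{-1}(1,\zeta,f_{z,T}(\zeta))$. Differentiating this in $\zeta$ gives
\begin{equation}\label{eq:cocycle}
g_{KT}(z+\zeta/T)=d_K\,u_{f_{z,T}}(\zeta)\,g_T(z).
\end{equation}
As $T\to\infty$, the function $f_{z,T}$ tends to the quadratic form $Q_z=\frac12\nabla^2f(z)$, together with its derivatives, uniformly for bounded $\zeta$. In particular, moving $z$ by $O(1/T)$ changes $\Lambda_T(z)$ by a bounded matrix.

A subspace $P$ is \emph{rational} for a unimodular lattice if it is spanned by lattice vectors. Let $\cov(P)$ be the covolume of the sublattice in $P$, with $\cov(\{0\})=1$. We recall from \cite[\S5]{EMM98} that
\begin{equation}\label{eq:submod}
\cov(P\cap P')\cov(P+P')\le\cov(P)\cov(P').
\end{equation}
Let $\alpha_j$ be the maximum of $1/\cov(P)$ over rational $P$ of dimension $j$, and put
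\[
\beta=\max(\alpha_1,\alpha_3),\qquad\alpha=\max(\alpha_2,\beta).
\]
By Minkowski's second theorem, a ball of radius $O(Z)$ contains $O(Z^4+Z^3\beta+Z^2\alpha_2)$ lattice points. If $v\in\mathcal S(T,Z)$ and $|z-z(v)|\le1/T$, then $|g_T(z)v|\ll Z$. So if $\mathcal V\subset\mathcal S(T,Z)$ and $U$ is the $1/T$-neighbourhood of $z(\mathcal V)$, then
\begin{equation}\label{eq:unfold}
\#\mathcal V\ll T^2\int_U\big(Z^4+Z^3\beta+Z^2\alpha_2\big)(\Lambda_T(z))\,dz .
\end{equation}

\subsection{Moments of the height}
\begin{lem}\label{lem:moment}
Fix $3/4<\theta<1$, and let $h=\alpha_1^{3/2}+\alpha_2^\theta+\alpha_3^{3/2}$. Then for $T\ge1$,
\[
\int_{D_{3r}}h(\Lambda_T(z))\,dz\ll_\theta\Delta^{3/2}.
\]
\end{lem}
\begin{proof}
Write $\ave{\cdot}$ for the average over $|\zeta|\le1$, and put $\theta_1=\theta_3=3/2$, $\theta_2=\theta$. Let $Q$ range over a compact set of non-degenerate binary quadratic forms. For a unit vector $w\in\bigwedge^j\R^4$ put $n(\zeta)=|d_Ku_Q(\zeta)w|$. We claim that
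\begin{equation}\label{eq:contract}
\ave{n^{-\theta_j}}\to0\quad\text{as }K\to\infty,\text{ uniformly in $w$ and $Q$}.
\end{equation}
The matrix $d_K$ multiplies each coordinate by $K$, $1$ or $1/K$; call the coordinates top, middle and bottom accordingly. For the moment let $X=(1,\zeta,Q(\zeta))$.

The top coordinates of $u_Q(\zeta)w$ are polynomials in $\zeta$ of bounded degree, and they do not all vanish identically. For $j=1$ the top coordinate is $w_3-\nabla Q(\zeta)\cdot w'+w_0Q(\zeta)$. For $j=3$, with $w$ viewed as a linear form, it is $w(X)$. For $j=2$ the top coordinates are $\pm w\wedge X\wedge\partial_iX$, and the $X\wedge\partial_iX$ span $\bigwedge^2\R^4$, as one sees by diagonalizing $Q$ and taking derivatives of order at most two at $0$. Hence for each fixed $y$, the area of $\{n\le y\}$ tends to zero uniformly as $K\to\infty$.

Suppose next that $n(\zeta)\le y$ with $y$ small. Then some bottom coordinate of $w$ is $\gg1$. The middle coordinates include
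\[
w'-w_0\zeta,\qquad w_{12}-\zeta_1w_{02}+\zeta_2w_{01},\qquad w'+w_3\nabla Q(\zeta)
\]
for $j=1,2,3$ respectively. So $\{n\le y\}$ has area $O(y^2)$ if $j=1,3$ and $O(y)$ if $j=2$, uniformly in $K$. Dominated convergence gives \eqref{eq:contract}.

Fix $K$ so that the averages in \eqref{eq:contract} are at most $1/8$. Given a unimodular lattice $\Lambda'$, let $P$ attain $\alpha_j(\Lambda')$. If $P$ has the least covolume in $d_Ku_Q(\zeta)\Lambda'$ for all $|\zeta|\le1$, then the average of $\alpha_j^{\theta_j}$ over these lattices is at most $\frac18\alpha_j(\Lambda')^{\theta_j}$. Otherwise $\Lambda'$ has a second $j$-dimensional rational subspace of covolume $\ll_K\cov(P)$. Then \eqref{eq:submod} gives $\alpha_j^2\ll\alpha_2$ if $j=1,3$, and $\alpha_2^2\ll\alpha_1\alpha_3+1$ if $j=2$. Since $\theta>3/4$, in both cases $\alpha_j^{\theta_j}\ll h^{1-c}$ for some $c>0$. Therefore
\[
\ave{h(d_Ku_Q(\zeta)\Lambda')}\le\tfrac14h(\Lambda')+O(1).
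\]
By \eqref{A} and \eqref{eq:cocycle}, for $T\ge T_1$ large and $\varrho\le4r$ we obtain
\[
\int_{D_\varrho}h(\Lambda_{KT}(z))\,dz\le\frac12\int_{D_{\varrho+1/T}}h(\Lambda_T(z))\,dz+O(1).
\]
We iterate this down to $T\le KT_1$, where $h\ll\Delta^{3/2}$. The radius grows in total by $O(1/T_1)$, which is less than $r$.
\end{proof}

\subsection{Planes near the cone}
Let $z_0\in D_r$, let $e\in\R^2$ be a unit vector, and let $\ell$ be an affine function of one variable with $|\ell(0)-f(z_0)|\le1$. Put
\begin{equation}\label{eq:line}
P=\operatorname{span}\{(1,z_0,\ell(0)),(0,e,\ell')\},\qquad G(\tau)=f(z_0+\tau e)-\ell(\tau).
\end{equation}
Let $d(P)=1$ in the first case of \eqref{B}. In the second case, let $d(P)$ be the distance from $P$ to $P_0$ in the Grassmannian.

\begin{lem}\label{lem:line}
We have $\sup_{[-r,r]}|G|\gg d(P)$. There is $c\in(0,1/2]$ with the following property. If $P\ne P_0$, $I\subset[-r,r]$ is an interval and $\eta>0$, then $\{\tau\in I:|G(\tau)|\le\eta\sup_I|G|\}$ is covered by $O(1)$ intervals of total length $O(\eta^c|I|)$.
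\end{lem}
\begin{proof}
Let $m=\sup_{[-r,r]}|G|$, and let $m^*$ be the supremum over the complex disc $|\tau|\le8r$. If $P$ is near $P_0$, parametrize the line as $(s,s+c_1s+c_2,c_3s+c_4)$, where $\max|c_i|\asymp d(P)$. Then
\[
G=(c_1s+c_2)\phi(s)-c_3s-c_4+O(d(P)^2),
\]
so $m\asymp m^*\asymp d(P)$ by \eqref{B}. If $|\ell'|$ is large, then $m\asymp m^*\asymp|\ell'|$. The remaining lines form a compact family, none of whose members lies in the graph, and for them $m\asymp m^*\asymp1$. These estimates persist under the perturbations allowed in Theorem~\ref{thm:count}(i).

As $m^*\ll m$, Jensen's formula shows that $G$ has $O(1)$ zeros in $|\tau|\le4r$. Write $G=pG_1$, with $p$ the monic polynomial having these zeros. The maximum principle gives $|G_1|\ll m$, and $|G_1|\gg m$ somewhere on $[-r,r]$. By Harnack's inequality $|G_1|\asymp m$ on $[-r,r]$. The claim now follows from the Remez inequality for $p$.
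\end{proof}

We also need a standard non-divergence estimate, in which $\|\cdot\|$ is the supremum norm.

\begin{lem}\label{lem:shear}
Let $L\subset\R^2$ be a lattice whose non-zero vectors have norm at least $\varrho$, let $J\ni0$ be an interval, and let $\eta\le1/4$. The set of $\tau\in J$ such that $\|(x,y+\tau x)\|<\eta\varrho$ for some non-zero $(x,y)\in L$ has measure at most $8\eta|J|$.
\end{lem}
\begin{proof}
The covolume of $L$ is at least $\varrho^2$. So the intervals $\{\tau:\|(x,y+\tau x)\|<\varrho/2\}$ attached to the primitive vectors $\pm(x,y)$ are disjoint, and none contains $0$. The part of such an interval where the norm is below $\eta\varrho$ has length at most $2\eta\varrho/|x|$. If this part meets $J$, then the whole interval meets $J$ in length at least $\varrho/(4|x|)$.
\end{proof}

For $v\in\mathcal S(T,Z)$, let $\alpha(v)$ and $\beta(v)$ be the values of $\alpha$ and $\beta$ at $\Lambda_T(z(v))$.

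\begin{prop}\label{prop:tail}
There are $C,c'>0$ such that for $H\ge C\Delta^{20}$,
\[
\#\{v\in\mathcal S(T,Z):\alpha(v)\ge H\}\ll T^2\Delta^4H^{-c'}.
\]
\end{prop}
\begin{proof}
By dyadic summation we may restrict to $H\le\alpha(v)<2H$. By \eqref{eq:unfold} and Lemma~\ref{lem:moment}, the number of such $v$ with $\beta(v)\ge H^{7/10}$ is $\ll T^2Z^4H\cdot\Delta^{3/2}H^{-21/20}$, which is acceptable.

For each remaining $v$ there is a rational plane $P$ whose covolume in $\Lambda_T(z(v))$ is $\asymp1/H$. It contains $v$, since otherwise $P+\R v$ would have covolume $O(Z/H)$, contradicting $\beta(v)<H^{7/10}$. In particular $P\ne P_0$. Let $S_P$ be the set of points $z(v)$ arising in this way from $P$, and let $U_P$ be its $1/T$-neighbourhood. Put
\[
K=H^{1/10},\qquad T'=T/K .
\]
In $\Lambda$ itself we have $1/\Delta\le\cov(P)\ll T/H$, so $T'\gg H^{4/5}$ is large.

With $c$ as in Lemma~\ref{lem:line}, we will construct sets $U'_P\subset D_{3r}$ such that
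\begin{equation}\label{eq:spread}
|U_P|\ll K^{-1-2c}|U_P'|,
\end{equation}
and such that for $z\in U_P'$ the following holds in the lattice $\Lambda_{T'}(z)$:
\begin{equation}\label{eq:good}
\parbox{0.82\textwidth}{$P$ has covolume $\ll H^{-9/10}$, while rational lines in $P$ and rational $3$-spaces containing $P$ have covolume $\gg H^{-8/10}$.}
\end{equation}
By \eqref{eq:submod} the sets $U'_P$ are then disjoint, so $\sum_P|U_P'|\ll\Delta^{3/2}(K/H)^\theta$ by Lemma~\ref{lem:moment}. Hence by \eqref{eq:unfold} the number of remaining $v$ is
\[
\ll T^2Z^4H\sum_P|U_P|\ll T^2\Delta^4K^{-2c}H^{1-\theta},
\]
and the choice $\theta=1-c/10$ proves the proposition.

Passing from $T$ to $T'$ changes covolumes by a factor at most $K$. So \eqref{eq:good} holds within distance $O(1/T')$ of $S_P$. If $e_3\in P$, then $S_P$ is a single point, and we take for $U_P'$ its $1/T'$-neighbourhood. Otherwise $S_P$ lies on a line, and for each $z_0\in S_P$ we can write $P$ as in \eqref{eq:line}.

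We first bound $d(P)$ from below. In the second case of \eqref{B}, a reduced basis of $P\cap\Lambda$ contains a vector outside $P_0$ of length $\ll\Delta T/H$. Its distance from $P_0$ is at least $\Delta^{-2}$, because $\Lambda$ is $\Delta$-bounded. Thus $d(P)\gg H/(\Delta^3T)$. In either case of \eqref{B}, Lemma~\ref{lem:line} gives $\sup_{[-r,r]}|G|\ge T'^{-2}$ if $C$ is large. So there is a shortest interval $I=[-\varrho,\varrho]\subset[-r,r]$ with
\[
\varrho\ge1/T',\qquad\sup\nolimits_I|G|\ge T'^{-2}.
\]

We claim that \eqref{eq:good} holds at $z=z_0+\tau e$ for at least half of all $\tau\in I$. Let $C_1$ be a large constant. The claim is clear if $\varrho\le C_1/T'$. Otherwise $|G|\le T'^{-2}$ on $I$. Since $G'''=O(1)$, interpolation on subintervals of length $C_1/T'$ gives
\[
G'\ll_{C_1}1/T',\qquad G''\ll C_1^{-2}+C_1/T'\qquad\text{on }I.
\]
Let $b(\tau)$ be the derivative of $f$ at $z_0+\tau e$ in the direction $e^\perp$. As $G''$ is small, \eqref{A} forces $|b'|\asymp1$ on $I$. For $v=x(1,z_0,\ell(0))+y(0,e,\ell')\in P$ we have
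\[
g_{T'}(z)v=\frac x{T'}(1,0,-T'^2G)+(y-\tau x)(0,e,-T'G'),
\]
which has length $\asymp\|(x/T',y-\tau x)\|$. The rational $3$-spaces containing $P$ correspond to primitive vectors $\xi$ of the dual lattice which vanish on $P$, and their covolumes are $|\xi\circ g_{T'}(z)^{-1}|$. In the frame given by $e,e^\perp$,
\[
\xi\circ g_{T'}(z)^{-1}=\big(T'G\xi_3,\ G'\xi_3,\ \xi'\cdot e^\perp+b(\tau)\xi_3,\ \xi_3/T'\big),
\]
which has length $\asymp\|(\xi_3/T',\xi'\cdot e^\perp+b(\tau)\xi_3)\|$. So up to bounded distortion we are dealing with two planar lattices undergoing a shear. Their covolumes stay constant, and two applications of Lemma~\ref{lem:shear}, with a small constant $\eta$, prove the claim.

From the intervals $I$ attached to the points of $S_P$, select a subfamily covering $S_P$ with overlap at most two. Let $U_P'$ be the $1/T'$-neighbourhood of the good halves just found. Then $|U_P'|\gg T'^{-1}\sum|I|$. At the points of $S_P\cap I$ we have $|G|\le T^{-2}\le K^{-2}\sup_I|G|$. Lemma~\ref{lem:line} and $|I|\ge K/T$ give
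\[
|U_P|\ll\frac1T\sum_I\Big(K^{-2c}|I|+\frac1T\Big)\ll\frac{K^{-2c}}T\sum_I|I| .
\]
This is \eqref{eq:spread}.
\end{proof}

\section{Equidistribution: Proof of Theorem~\ref{thm:count}}\label{sec:equi}

\subsection{Preparations}
Let $\mathcal X$ be the space of unimodular lattices in $\R^4$, with its invariant probability measure. Fix a non-degenerate binary form $Q$, and put $q_0(v)=v_0v_3-Q(v')$. The group $\SO(q_0)$ contains $d_K$ and $u_Q(\zeta)$. Let $\mathsf K$ be its standard maximal compact subgroup.

We use the following consequence of Ratner's theorem \cite[Theorem 4.4]{EMM98}. \emph{Let $\Phi\in C_c(\mathcal X)$, let $\psi$ be bounded and measurable on $\mathsf K$, let $\mathcal D\subset\mathcal X$ be compact, and let $\eta>0$. There are finitely many closed $\SO(q_0)$-orbits of finite volume such that, for every compact $\mathcal D'\subset\mathcal D$ avoiding them and all large $K$,}
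\begin{equation}\label{eq:EMM}
\Big|\int_{\mathsf K}\Phi(d_K\mathsf k\Lambda')\psi(\mathsf k)\,d\mathsf k-\int_{\mathcal X}\Phi\int_{\mathsf K}\psi\Big|\le\eta\qquad(\Lambda'\in\mathcal D').
\end{equation}

The same holds, with error $2\eta$, for the average of $\Phi(d_Ku_Q(\zeta)\Lambda')$ over a small disc $|\zeta|\le\zeta_0(\Phi,\eta)$. Indeed, the Iwasawa decomposition gives $u_Q(\zeta)=p(\zeta)\mathsf k(\zeta)$, with $d_Kp(\zeta)d_K^{-1}$ close to the identity for all $K\ge1$. The map $\zeta\mapsto\mathsf k(\zeta)$ is a local chart on the quotient of $\mathsf K$ by the centralizer of $d_K$. Thickening it by a small neighbourhood of the identity in the centralizer produces a density $\psi$, and $\Phi$ is uniformly continuous.

\begin{lem}\label{lem:equi}
Suppose that the graph of $f$ does not lie in a quadric. For $z$ uniformly distributed in $D_{2r}$, the pair $(z,\Lambda_T(z))$ equidistributes in $D_{2r}\times\mathcal X$ as $T\to\infty$. The same holds for $(z,g_T(z)\Gamma)$ in $D_{2r}\times\SL_4(\R)/\Gamma$, if $\Gamma$ has finite index in the stabilizer of $\Lambda$.
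\end{lem}
\begin{proof}
We work on a small disc $D$. Near $D$ write $Q_z=Q\circ B(z)$, with $B(z)$ analytic and of positive determinant. Let $m(z)\in\SL_4(\R)$ be the positive multiple of $\operatorname{diag}(1,B(z),1)$. It suffices to show that $\Lambda^*_T(z)=m(z)\Lambda_T(z)$ equidistributes for $z\in D$. By \eqref{eq:cocycle}, for fixed $K$,
\[
\Lambda_{KT}^*\big(z+B(z)^{-1}\zeta/T\big)=(1+o(1))\,d_Ku_Q(\zeta)\Lambda_T^*(z).
\]
So, with $\ave{\cdot}$ now the average over $|\zeta|\le\zeta_0$,
\[
\int_D\Phi(\Lambda^*_{KT}(z))\,dz=\int_D\ave{\Phi(d_Ku_Q(\zeta)\Lambda_T^*(z))}dz+o(1).
\]
By Lemma~\ref{lem:moment} there is a compact $\mathcal D$, independent of $T$, which contains $\Lambda_T^*(z)$ for all $z$ outside a set of measure $\eta$. Let $\mathcal O$ be one of the exceptional orbits for \eqref{eq:EMM}. Call $z\in D$ \emph{bad} if $\Lambda_T^*(z)\in\mathcal D\cap g\mathcal O$ for some $g$ with $|g-1|<\eps$. It remains to show that for large $T$ the measure of the bad set is bounded by a quantity tending to $0$ with $\eps$. We use the linearization method of \cite{DM}.

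By Borel's density theorem there is $c_0>0$ such that $q_0$ takes values in $c_0\Z$ on every lattice in $\mathcal O$. For a non-zero quadratic form $q$ with $q(\Lambda)\subset c_0\Z$, put
\[
N_q(z)=\big\|q\circ(m(z)g_T(z))^{-1}-q_0\big\| .
\]
At each bad $z$ there is such a $q$ with $N_q(z)\ll\eps$. By compactness there is $\varrho>0$ such that, when $\Lambda^*_T(z)\in\mathcal D$, at most one $q$ has $N_q(z)\le\varrho$. The coefficient of $v_0^2$ shows that $N_q(z)\gg T^2|q(X(z))|$. Since the graph lies in no quadric, the supremum of $N_q$ over any disc of fixed radius is $\gg T^2$, uniformly in $q$.

Around a bad point, take the largest disc on which its function $N_q$ is at most $\varrho$. The radius tends to zero as $T\to\infty$. Every bad point in this disc satisfies $N_q\ll\eps$, with the same $q$. Now $N_q$ is a maximum of absolute values of functions from a fixed finite-dimensional space of analytic functions. By \cite[Proposition 3.4]{KM} there is $c>0$ such that, on any small disc, such a function is below $y$ times its supremum on a proportion $O(y^c)$ of the disc. So the bad points fill a proportion $O((\eps/\varrho)^c)$ of our disc. Besicovitch's covering theorem gives the same bound for the whole bad set, which proves the first assertion.

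On the finite cover, any limit measure projects to the product measure, and so is absolutely continuous. By \eqref{eq:cocycle} it is invariant under $(z,g\Gamma)\mapsto(z,u_{Q_z}(\zeta)g\Gamma)$. By Moore's ergodicity theorem its density is constant on almost every fibre.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:count}}
For (i), take $H=C\Delta^A$ with $A\ge\max(20,4/c')$. By Proposition~\ref{prop:tail}, $O(T^2)$ vectors have $\alpha(v)\ge H$. By \eqref{eq:unfold}, Lemma~\ref{lem:moment} and H\"older's inequality, the number of the others is
\[
\ll T^2\big(Z^4+Z^3\Delta+Z^2\Delta^{3/2}H^{1-\theta}\big).
\]
We choose $\theta=1-1/(6A)$ and use $Z\le\Delta^{1/2}$.

For (ii), let $\omega\in C_c(\R^2)$ have integral $1$. For $p\in\R^4$ with $p_0>0$, write $\zeta=p'/p_0$ and put
\[
\chi_{z,T}(p)=\Psi\big(p_0,\ z+\zeta/T,\ p_3-p_0f_{z,T}(\zeta)\big)\,\omega(\zeta).
\]
Then $\chi_{z,T}(g_T(z)v)=\Psi_T(v)\,\omega(T(z(v)-z))$, and hence
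\begin{equation}\label{eq:unfold2}
T^{-2}\Psi_T(v)=\int_{D_{2r}}\chi_{z,T}(g_T(z)v)\,dz .
\end{equation}
The functions $\chi_{z,T}$ have a common compact support, and converge uniformly to a continuous family $\chi_z$.

Sum \eqref{eq:unfold2} over $v\in\mathcal L\setminus P_0$. Only vectors in $\mathcal S(T/C_2,C_2^2)$ occur, where $C_2$ depends on $\Psi$, and we may enlarge $\Delta$ so that $C_2^2\le\Delta^{1/2}$. Insert into the integral a continuous function of $\Lambda_T(z)$ with values in $[0,1]$, equal to $1$ for $\alpha\le H$ and to $0$ for $\alpha\ge2H$. By Proposition~\ref{prop:tail} this costs $O(H^{-c'})$. We may then restore the vectors of $P_0$ at cost $O_H(1/T)$, since they contribute only when $z_1-z_2=O(1/T)$.

Now apply Lemma~\ref{lem:equi}, with $\Gamma$ the subgroup acting trivially on $\Lambda/4\Lambda$, and let $H\to\infty$. Siegel's formula for congruence subgroups (see \cite[\S7]{MSt}) says that the mean of $\sum_{v\in\mathcal L\setminus\{0\}}\chi(gv)$ over $\SL_4(\R)/\Gamma$ is $4^{-4}\int\chi$. Therefore
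\[
\lim_{T\to\infty}T^{-2}\sum_{v\in\mathcal L\setminus P_0}\Psi_T(v)=4^{-4}\iint\chi_z(p)\,dp\,dz .
\]
Integrating \eqref{eq:unfold2} over $v$ shows that $T^{-2}\int\Psi_T$ tends to the same double integral. \qed

\section{Ellipses and ellipsoids}\label{sec:spec}

\subsection{The eigenvalues}
We scale the ellipse to be $X_1^2/b_3+X_2^2/(b_3-1)\le1$, and put
\[
b_1=0,\quad b_2=1,\quad w(t)=\tfrac12|t(t-1)|^{-1/2},\quad J=(b_3,\infty).
\]
We write the ellipsoid as $\sum X_i^2/b_i=1$ with $0<b_1<b_2<b_3$, and put
\[
w(t)=\frac12\Big|\frac t{(t-b_1)(t-b_2)(t-b_3)}\Big|^{1/2},\quad J=(-\infty,0).
\]
Confocal coordinates identify a quadrant of the ellipse, or an octant of the ellipsoid, with the rectangle $b_1\le t_1\le b_2\le t_2\le b_3$. The metric is
\[
(t_2-t_1)(d\xi_1^2+d\xi_2^2),\qquad\xi_j=\Big|\int_{b_2}^{t_j}w(t)\,dt\Big|\in[0,l_j].
\]
A symmetry class amounts to a choice of Dirichlet or Neumann conditions on the sides, with the same choice on $t_1=b_2$ and $t_2=b_2$. Put $\pi_i=1/2$ or $\pi_i=0$ according as the condition at $b_i$ is Dirichlet or Neumann. For the ellipse, $\pi_3$ is the same in all classes.

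For an eigenvalue $\lambda=k^2>0$, separation of variables gives
\begin{equation}\label{eq:ode}
y_j''+k^2q_jy_j=0,\qquad q_1=a-t_1(\xi_1),\quad q_2=t_2(\xi_2)-a .
\end{equation}
Each $q_j$ is analytic and increasing, and is even about $0$ with $q_j''(0)>0$. It is also even about $l_j$ with $q_j''(l_j)<0$, except at the boundary of the ellipse, where $q_2'(l_2)>0$.

The eigenvalues of a class are indexed by the pairs $\bn=(n_1,n_2)\in\Z_{\ge0}^2$, where $n_j$ is the number of interior zeros of $y_j$. Indeed, the sum of the $n_1$-th eigenvalue of $-\partial^2+\lambda t_1$ and the $n_2$-th eigenvalue of $-\partial^2-\lambda t_2$ decreases strictly from a non-negative value at $\lambda=0$ to $-\infty$, so it vanishes exactly once. The separation constant $a$ of a positive eigenvalue lies in $(b_1,b_3)$.

Define the actions and the shifts
\[
\gamma(a)=(I_1(a),I_2(a)),\qquad I_j(a)=\frac1\pi\int_0^{l_j}\sqrt{\max(q_j,0)}\,d\xi_j,
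\]
\begin{equation}\label{eq:mu}
\mu^-=(\pi_1+\tfrac14,\ \pi_2+\pi_3),\qquad\mu^+=(\pi_1+\pi_2,\ \pi_3+\tfrac14).
\end{equation}
The \emph{label} of an eigenvalue is $x=\bn+\mu^-$ if $a<b_2$, and $x=\bn+\mu^+$ otherwise. We call $b_2$ (the separatrix) a \emph{singular value}, with exponent $p=1$. For the ellipse $b_3$ (the whispering gallery) is a second singular value, with $p=3/2$.

\begin{lem}\label{lem:wkb}
As $k\to\infty$, the difference $x-k\gamma(a)$ is
\begin{enumerate}
\item[(i)] $c(a)/k+o(1/k)$, uniformly on compact subsets of $(b_1,b_2)\cup(b_2,b_3)$, where $c(a)$ is continuous and independent of the class;
\item[(ii)] $O(1/k)$, if $a$ stays away from the singular values;
\item[(iii)] $O(1/(k\eps^p))$, if $a$ is at small distance $\eps$ from a singular value and $k\eps^p\ge1$;
\item[(iv)] $O(\log k)$ in all cases.
\end{enumerate}
\end{lem}
\begin{proof}
We drop the index $j$. Where $q>0$, put $Y=q^{1/4}y$ and $d\tau=\sqrt q\,d\xi$, and define a continuous phase by $\cot\vartheta=Y_\tau/(kY)$, so that it passes $i\pi$ at the $i$-th interior zero of $y$. Then
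\begin{equation}\label{eq:phase}
\frac{d\vartheta}{d\xi}=k\sqrt q+\frac1k\,q^{-1/4}(q^{-1/4})''\sin^2\vartheta .
\end{equation}
If $q(0)>0$, then $\vartheta(0)$ is $0$ (Dirichlet) or $\pi/2$ (Neumann). At the other end $\vartheta(l)$ is $(n+1)\pi$ (Dirichlet) or $(n+\frac12)\pi-\arctan\big(q'/(4kq^{3/2})\big)$ (Neumann).

If $q(0)<0$ we use the Airy expansion at a simple turning point \cite[Ch.~11, \S7]{Ol}, in the following form. Let $\tilde q$ range over a bounded set in $C^\infty[-1,1]$ with $\tilde q(\xi)/\xi\gg1$. Let $y\not\equiv0$ solve $y''+\kappa^2\tilde qy=0$ with $\kappa\gg1$ and $yy'\ge0$ at $-1$. Then the phase at $1$ is
\[
\kappa\int_0^1\sqrt{\tilde q}+\frac\pi4+\frac{c(\tilde q)}\kappa+O(\kappa^{-2}),
\]
with $c$ bounded and continuous in $\tilde q$. (The sign condition makes the $\mathrm{Bi}$ component exponentially small.) Let $\xi_0$ be the zero of $q$. We apply this after rescaling the interval of radius $\min(\xi_0,l-\xi_0)$ about $\xi_0$. The sign condition holds because $yy'$ vanishes at $0$ and increases while $q<0$. Beyond this interval we integrate \eqref{eq:phase}.

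In case (i) we have $\kappa\asymp k$, and $\sin^2\vartheta$ averages to $1/2$. This gives (i), with the shifts \eqref{eq:mu}. Near $b_2$ we have $q-q(0)\asymp\xi^2$ and $q(0)=\pm\eps$. A turning point then has $\xi_0\asymp\sqrt\eps$ and $\kappa\asymp k\eps$, and the last term of \eqref{eq:phase} contributes $\ll k^{-1}\int_0^\infty(\eps+\xi^2)^{-3/2}d\xi\ll1/(k\eps)$. Near the singular value $b_3$ we have $l-\xi_0\asymp\eps$ and $\kappa\asymp k\eps^{3/2}$, and the Neumann correction is $O(1/\kappa)$. This gives (iii).

What remains of (ii) is the Bohr--Sommerfeld rule near the bottom of a non-degenerate well, see \cite{CdV}. Explicitly, after reflection in $l$, the Liouville transformation of \cite{Ol2} turns \eqref{eq:ode} into $Y''+\big(k^2(4I_j(a)-\zeta^2)+O(1)\big)Y=0$. Comparison with the harmonic oscillator by min-max gives $4k^2I_j(a)=(2N+1)k+O(1)$, where $N=2n$ (Neumann) or $N=2n+1$ (Dirichlet).

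Finally, the computation of the phase did not use the boundary condition at $l$. For fixed $k$ the number of zeros is monotone in $a$, by Sturm's theorem. When $k\eps^p<1$ we compare with the values of $a$ at which $k\eps^p=1$. The actions there differ from those at $a$ by $O(k^{-1}\log k)$, which gives (iv).
\end{proof}

\subsection{The condition \eqref{A}}
Put $S=I_1+I_2$. Let $I=I_2$ and $J'=(b_2,b_3)$ for $a<b_2$, and let $I=I_1$ and $J'=(b_1,b_2)$ for $a>b_2$. Then
\begin{equation}\label{eq:periods}
I'(a)=\pm\frac1{2\pi}\int_{J'}\frac{w(t)\,dt}{|t-a|^{1/2}},\qquad S'(a)=\pm\frac1{2\pi}\int_J\frac{w(t)\,dt}{|t-a|^{1/2}} ,
\end{equation}
where the sign of $S'$ is $+$ for the ellipse and $-$ for the ellipsoid. The first formula is immediate. For the second, take the branch of the integrand which is holomorphic in the upper half-plane. It is $O(|t|^{-3/2})$ at infinity, so its integral over $\R$ vanishes. Separating real and imaginary parts gives
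\[
\Big(\int_{b_1}^{\min(a,b_2)}-\int_{\max(a,b_2)}^{b_3}\Big)\frac{w(t)\,dt}{|t-a|^{1/2}}=\pm\int_J\frac{w(t)\,dt}{|t-a|^{1/2}},
\]
and the left side is $2\pi S'(a)$.

The formulas \eqref{eq:periods} continue the two arcs of $\gamma$ analytically, to $(-\infty,b_2)$ and $(b_2,b_3)$ for the ellipse, and to $(0,b_2)$ and $(b_2,\infty)$ for the ellipsoid. We call the two resulting curves the \emph{branches}. On each of them $S$ is strictly monotone. The quotients $I''/I'$ and $S''/S'$ are weighted means of $1/(2(t-a))$ over the disjoint intervals $J'$ and $J$, neither of which contains $a$. So they are different, and \emph{the curvature of the branches never vanishes}.

We record the behaviour at the ends. We have $w(t)\sim w_0|t-b_2|^{-1/2}$ near $b_2$. For $a=b_2\pm\eps\tau$ and $\eps\to0$, it follows from \eqref{eq:periods} that
\begin{equation}\label{eq:log}
I'(a)\sim\pm\frac{w_0}{2\pi}\log\frac1\eps,\qquad I''(a)\sim-\frac{w_0}{2\pi\eps\tau},
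\end{equation}
locally uniformly in $\operatorname{Re}\tau>0$, while $S$ is analytic at $b_2$ with $S'(b_2)\ne0$. So the tangent at $\gamma(b_2)$ has direction $(1,-1)$, and at arclength $\ell$ from this point the curvature is $\ell^{-1+o(1)}$. The branch with unbounded parameter has infinite length. The other has finite length. At its second end $I$ is analytic with $I'\neq0$ and $S'$ is bounded, so the curvature is $\asymp|S''|$. This is $\asymp\ell^{-1/2}$ for the ellipse and $\asymp\log(1/\ell)$ for the ellipsoid.

Since $I_1$ increases and $I_2$ decreases, each non-zero $x$ in the closed positive quadrant is uniquely of the form
\[
x=F(x)\,\gamma(a(x)),\qquad F(x)>0 .
\]
At non-singular $a$ we have $\det(\gamma,\gamma')\ne0$. So $F$ and $a(\cdot)$ are analytic on an open cone $\mathcal U$, which contains all non-singular directions and extends slightly beyond the non-singular edges of the quadrant.

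Consider the cone $F(x)=F(y)$ near a point $(\gamma(a),\gamma(\tilde a))$ of $\mathcal U\times\mathcal U$. Write
\[
x=x_0\gamma(a)+x_1\gamma'(a),\quad y=y_0\gamma(\tilde a)+y_1\gamma'(\tilde a),\quad v=(x_0,x_1,y_1,x_0-y_0).
\]
Then $F(x)=x_0(1+\psi(x_1/x_0))$, where $\psi(0)=\psi'(0)=0\ne\psi''(0)$, and likewise for $y$ with a function $\tilde\psi$. The cone is given by $v_3=v_0f(z(v))$, with
\begin{equation}\label{eq:f}
f(z)=\tfrac12\tilde\psi''(0)z_2^2-\tfrac12\psi''(0)z_1^2+O(|z|^3).
\end{equation}
Thus \eqref{A} holds for small $r$.

\subsection{The condition \eqref{B}}
\begin{lem}\label{lem:sym}
If $M\in\GL_2(\R)$ maps an arc of a branch into a branch, then $M$ is the identity.
\end{lem}
\begin{proof}
Parametrize the image of the first branch, and the second branch, by arclength. These analytic curves agree on an interval. Neither can be continued past an end at finite distance, because its curvature blows up there. So they coincide. Comparing lengths, we see that $M$ maps a branch onto itself. It cannot exchange the two ends, in view of the rates of blow-up. Hence $M$ fixes $\gamma(b_2)$ and preserves the direction $(1,-1)$, so it preserves the sum of the two coordinates. That sum is $S$, which is injective on the branch. So $M$ fixes the branch pointwise.
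\end{proof}

\begin{prop}\label{prop:regular}
For $\Phi\in C_c(\mathcal U\times\mathcal U\times\R)$ put $\Phi_R(x,y)=\Phi(x/R,y/R,F(x)^2-F(y)^2)$. Then for $\mu,\tilde\mu\in\frac14\Z^2$, as $R\to\infty$,
\[
\sum_{\substack{x\in\Z^2+\mu,\ y\in\Z^2+\tilde\mu\\x\ne y}}\Phi_R(x,y)=\iint\Phi_R(x,y)\,dx\,dy+o(R^2).
\]
\end{prop}
\begin{proof}
By a partition of unity we may work in one of the charts \eqref{eq:f}. If $a=\tilde a$, then $P_0=\{x=y\}$. If $a\ne\tilde a$, we take the chart so small that it avoids $x=y$.

A segment in the graph of $f$ gives a plane, an open part of which lies in the cone. This plane projects isomorphically to both factors, because $F$ is not linear on any open set. So it is of the form $y=Mx$ with $F(Mx)=F(x)$ on an open set, and $M=1$ by Lemma~\ref{lem:sym}. When $a=\tilde a$, implicit differentiation gives $\phi(s)=\partial_{x_1}F/\partial_{x_0}F$, evaluated at $(x_0,x_1)=(1,s)$. A linear relation among $1,s,\phi,s\phi$ would thus say that $\nabla F(x)\cdot Bx\equiv0$ for a matrix $B\ne0$. Then $e^{tB}$ would preserve $F$ locally for small $t$, contradicting Lemma~\ref{lem:sym}. This proves \eqref{B}.

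If the cone lay in a quadric, fixing a generic $x$ would place a branch in a non-degenerate conic. This is impossible, as the branches have unbounded curvature.

We apply Theorem~\ref{thm:count}(ii) to the image of $\frac14\Z^4$, scaled to be unimodular, with $T$ a constant multiple of $R$. The difference $F(x)^2-F(y)^2$ equals $v_3-v_0f(z(v))$ times a non-vanishing analytic function, homogeneous of degree one. So in the variables of that theorem the functions $\Phi_R$ have a common compact support and converge uniformly. The result follows.
\end{proof}

\subsection{The singular values}
For a finite set $\mathcal B$ of eigenvalues, let $\|\mathcal B\|$ be the $L^2(\R)$-norm of the function $E\mapsto\#\{\lambda\in\mathcal B:|\lambda-E|\le1\}$. This is subadditive in $\mathcal B$, and $\|\mathcal B\|^2$ is comparable to the number of pairs in $\mathcal B\times\mathcal B$ at distance at most $2$. By Cauchy--Schwarz, the number of pairs in $\mathcal B\times\mathcal B'$ at bounded distance is $O(\|\mathcal B\|\|\mathcal B'\|)$.

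\begin{prop}\label{prop:singular}
Let $\mathcal B(R,\eta)$ be the set of eigenvalues in a given class with $k\asymp R$ and $\min_i|a-b_i|\le\eta$. For small $\eta>0$,
\[
\limsup_{R\to\infty}R^{-2}\|\mathcal B(R,\eta)\|^2\ll\eta^{1/5}.
\]
\end{prop}
\begin{proof}
Near a non-singular $b_i$ we have $\lambda=F(x)^2+O(1)$ by Lemma~\ref{lem:wkb}(ii). Proposition~\ref{prop:regular} then bounds the number of pairs, including those with $x=y$, by $O(\eta R^2)+o(R^2)$.

Now let $b$ be a singular value. Consider first the eigenvalues with $R|a-b|^p\le R^{1/100}$, and let $k$ range over an interval of length one. If $b=b_2$, Lemma~\ref{lem:wkb}(iv) confines $\bn$ to a disc of radius $O(R^{1/100}\log R)$. If $b=b_3$, it confines $\bn$ to a rectangle with sides $O(R^{34/100})$ and $O(R^{1/100})$. So these eigenvalues form $O(R\cdot R^{7/10})$ close pairs.

We split the other eigenvalues into the sets $\mathcal B_\eps$ on which $a=b\pm\eps\tau$ with $1\le\tau\le1+r/4$. Here $r$ is a small constant, the sign is fixed, and $\eps\le\eta$ runs through a geometric progression with $R\eps^p\gg R^{1/100}$. By subadditivity it suffices to prove that
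\begin{equation}\label{eq:sector}
\|\mathcal B_\eps\|^2\ll\eps^{1/5}R^2 .
\end{equation}

\emph{The rescaled curve.} View $\gamma$ as a function of $\tau$. Let $\be_0$ and $\be_1$ be the values of $\gamma$ and $\gamma_\tau$ at $\tau=1$, and let $\delta=|\det(\be_0,\be_1)|$. Write
\[
\gamma=(1-\sigma A(\tau))\be_0+B(\tau)\be_1,
\]
with $\sigma$ chosen so that $A''(1)=1$. Then $A(1)=A'(1)=B(1)=0$, and
\[
B'=\frac{\det(\be_0,\gamma_\tau)}{\det(\be_0,\be_1)},\qquad\sigma A''=-\frac{\det(\gamma_{\tau\tau},\be_1)}{\det(\be_0,\be_1)} .
\]
At $b_2$, \eqref{eq:log} gives $B'\to1$ and $A''\to1/\tau$ as $\eps\to0$. At $b_3$, $I_1$ is analytic with $I_1,I_1'>0$, and $I_2$ is $(b_3-a)^{3/2}$ times a positive analytic function. This gives $B'\to\tau^{1/2}$ and $A''\to\tau^{-1/2}$. The convergence is uniform on a complex neighbourhood of $\tau=1$. The same computations give the orders of magnitude in the first three columns below, where $L=\log(1/\eps)$. The last three columns are defined by
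\[
W=\frac{|\be_1|}{\delta\eps^p},\qquad\Delta_0=(\delta^2|\sigma|)^{-1/4},\qquad Z_0=\frac{(W/|\sigma|)^{1/2}}{\Delta_0}.
\]
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccc|ccc}
b&|\be_1|&\delta&|\sigma|&W&\Delta_0&Z_0\\\hline
b_2&\eps L&\eps L&\eps/L&\eps^{-1}&\eps^{-3/4}L^{-1/4}&\eps^{-1/4}L^{3/4}\\
b_3&\eps&\eps^{3/2}&\eps&\eps^{-2}&\eps^{-1}&\eps^{-1/2}
\end{array}
\]
In both cases
\begin{equation}\label{eq:sizes}
|\sigma|\ll|\be_1|\ll1/\Delta_0,\qquad1\ll Z_0\ll\Delta_0^{1/2}.
\end{equation}
We have $F(\be_0+s\be_1)=1+\sigma\psi_\eps(s)$, where $\psi_\eps=A/(1-\sigma A)$ at $s=B/(1-\sigma A)$. Hence $\psi_\eps\to\psi_0$ uniformly on a complex disc about $0$, with
\[
\psi_0''(s)=(1+ps)^{-\nu},\qquad\nu=1\text{ at }b_2,\quad\nu=4/3\text{ at }b_3 .
\]

\emph{The rescaled cone.} For $x=x_0\be_0+x_1\be_1$ and $y=y_0\be_0+y_1\be_1$ put
\[
v=\frac4{\Delta_0}\Big(x_0,\ x_1,\ y_1,\ \frac{x_0-y_0}\sigma\Big).
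\]
The cone $F(x)=F(y)$ becomes $v_3=v_0f_\eps(z(v))$, where
\[
f_\eps=(1-\sigma f_\eps)\,\psi_\eps\Big(\frac{z_2}{1-\sigma f_\eps}\Big)-\psi_\eps(z_1).
\]
So $f_\eps(s,s)=0$, and $f_\eps\to f_0=\psi_0(z_2)-\psi_0(z_1)$ uniformly on the complex ball $|z|<10r$, if $r$ is small.

The limit $f_0$ clearly satisfies \eqref{A}. Suppose that it is affine along a line $z+t(c_1,c_2)$. Then $c_1^2\psi_0''(z_1+tc_1)=c_2^2\psi_0''(z_2+tc_2)$, so $c_1c_2\neq0$ and
\[
|c_1|^{-2/\nu}(1+pz_1+ptc_1)=|c_2|^{-2/\nu}(1+pz_2+ptc_2).
\]
As $\nu\ne2$, this forces $c_1=c_2$ and $z_1=z_2$. A linear relation among $1,s,\phi,s\phi$ would make $\phi=\psi_0'$ a quotient of affine functions, which is impossible for $\nu\ne0,2$. So $f_0$ satisfies \eqref{B}, and Theorem~\ref{thm:count}(i) applies to $f_\eps$ uniformly for small $\eps$.

\emph{The rescaled lattice.} The image $\Lambda$ of $\frac14\Z^4$ under $(x,y)\mapsto v$ is unimodular. The inverse map has columns $\Delta_0/4$ times
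\[
(\be_0,\be_0),\quad(\be_1,0),\quad(0,\be_1),\quad(0,-\sigma\be_0).
\]
By \eqref{eq:sizes} the first column is $O(\Delta_0)$ and the others are $O(1)$. So all exterior powers of the inverse map have norm $O(\Delta_0)$, and all sublattices of $\Lambda$ have covolume $\gg1/\Delta_0$. The plane $P_0=\{x=y\}$ has covolume $\asymp1/(\delta\Delta_0^2)=|\sigma|^{1/2}$. Thus $\Lambda$ is $O(\Delta_0)$-bounded.

\emph{The count.} For an eigenvalue in $\mathcal B_\eps$, Lemma~\ref{lem:wkb}(iii) gives $x-k\gamma(a)\ll1/(R\eps^p)$. In the basis $\be_0,\be_1$ this error has coordinates $O(W/R)$ and $O(W/(R|\be_1|))$, both of which are $o(R)$. Since $|\sigma|\ll|\be_1|$, we get $F(x)=k+O(W/R)$.

Two distinct members of $\mathcal B_\eps$ at distance at most $2$ therefore have labels $x\ne y$ with $F(x)-F(y)\ll W/R$. As $\partial F/\partial y_0\asymp1$, the corresponding $v\in\Lambda\setminus P_0$ satisfies
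\[
v_0\asymp\frac R{\Delta_0},\qquad z(v)\in D_r,\qquad\frac{v_3}{v_0}-f_\eps(z(v))\ll\frac W{|\sigma|R^2}.
\]
So $v\in\mathcal S(T,Z)$ with $Z\asymp Z_0$ and $T\asymp R/(Z_0\Delta_0)\gg R^{1/100}/\log R$. In view of \eqref{eq:sizes} we may apply Theorem~\ref{thm:count}(i), with $\Delta$ a large constant times $\Delta_0$. The number of such pairs is then
\[
\ll T^2Z^2\Delta_0^{5/3}\ll R^2\Delta_0^{-1/3}\ll\eps^{1/5}R^2 .
\]
The labels lie in a parallelogram of area $O(\delta R^2)$ and diameter $O(R)$, so there are $O(\delta R^2)$ diagonal pairs. This proves \eqref{eq:sector}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
In the coordinates $(F^2,a)$, Lebesgue measure on the quadrant is $d(F^2)\,d\mathsf m(a)$, where
\[
d\mathsf m(a)=\tfrac12|\det(\gamma(a),\gamma'(a))|\,da .
\]
By Lemma~\ref{lem:wkb}(iv) we have $\lambda\sim F(x)^2$ and $a=a(x)+o(1)$ uniformly. In particular each class has density $\rho=\mathsf m([b_1,b_3])$.

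Fix two classes, possibly equal, and non-negative functions $\varphi\in C_c(\R)$ and $\omega\in C_c((0,\infty))$. Consider
\[
\Sigma(R)=\sum\omega(\lambda/R^2)\,\varphi(\lambda-\tilde\lambda),
\]
where $\lambda$ runs over the first class and $\tilde\lambda$ over the second, and no eigenvalue is paired with itself. Let $x$ and $y$ be their labels. Let $\chi$ be continuous with values in $[0,1]$, equal to $0$ near the $b_i$ and to $1$ at distance at least $\eta/2$ from them. Let $\Sigma_\chi(R)$ be the same sum with the additional weight $\chi(a(x))\chi(a(y))$.

On the support of this weight, the labels run over all points of $\Z^2+\mu^\pm$ in the respective sectors. There Lemma~\ref{lem:wkb}(i) gives
\begin{equation}\label{eq:F0}
\lambda=F(x)^2+F_0(a(x))+o(1),
\end{equation}
where $F_0(a)=-2\nabla F(\gamma(a))\cdot c(a)$ is continuous and independent of the class. By Proposition~\ref{prop:regular} and uniform continuity, the terms with $x\ne y$ contribute
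\[
R^2\int\omega\int\varphi\ \Big(\int\chi\,d\mathsf m\Big)^2+o(R^2).
\]
The shift $F_0(a(x))-F_0(a(y))$ has disappeared in the integration over $F(y)^2$.

Terms with $x=y$ occur only for two different classes whose shifts $\mu^\pm$ agree modulo $\Z^2$. For such terms $\lambda-\tilde\lambda=o(1)$ by \eqref{eq:F0}. So each sign for which the shifts agree contributes
\[
R^2\varphi(0)\int\omega\int_{\pm(a-b_2)>0}\chi\,d\mathsf m+o(R^2).
\]

By Propositions~\ref{prop:regular} and~\ref{prop:singular}, applied with one fixed $\eta$, the set of all eigenvalues with $k\asymp R$ has norm $O(R)$. Hence, by Proposition~\ref{prop:singular} and Cauchy--Schwarz,
\[
\limsup_{R\to\infty}R^{-2}|\Sigma(R)-\Sigma_\chi(R)|\ll\eta^{1/10}.
\]
We let $\eta\to0$, approximate the indicator function of $(1/2,1]$ from above and below by functions $\omega$, and sum over dyadic ranges. This gives
\begin{equation}\label{eq:final}
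\lim_{E\to\infty}\frac1E\sum_{\lambda,\tilde\lambda\le E}\varphi(\lambda-\tilde\lambda)=\rho^2\int\varphi+\mathsf m_0\,\varphi(0),
\end{equation}
again with no eigenvalue paired with itself. For equal classes $\mathsf m_0=0$, and replacing $\varphi$ by $\varphi(\rho\,\cdot)$ proves the first assertion of the theorem. For different classes, $\mathsf m_0$ is the $\mathsf m$-measure of those sides of $b_2$ on which their shifts agree modulo $\Z^2$.

By \eqref{eq:mu}, each class shares $\mu^+$ modulo $\Z^2$ with exactly one other class, obtained by changing $\pi_1$ and $\pi_2$. For the ellipsoid it also shares $\mu^-$ with exactly one other class, obtained by changing $\pi_2$ and $\pi_3$. For the ellipse $\pi_3$ is fixed, so the four shifts $\mu^-$ are distinct modulo $\Z^2$. Summing \eqref{eq:final} over all ordered pairs of classes, and normalizing by the density $4\rho$ or $8\rho$ of the full spectrum, we obtain $dR_2=dx+p_\Omega\delta_0$. Here $p_\Omega=1$ for the ellipsoid, and for the ellipse
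\begin{equation}\label{eq:p}
p_\Omega=\frac{\mathsf m([b_2,b_3])}{\mathsf m([b_1,b_3])}.
\end{equation}
This completes the proof. \qed

\end{document}
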